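\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Submetries of spheres with small fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider transnormal submetries of the round sphere $\Sp^{n-1}$ with connected fibers, for instance singular Riemannian foliations with closed leaves. If such a submetry is isotypic and its fibers have smaller dimension than its base, we show that it is the orbit map of a representation, unless the octonionic Hopf fibration occurs as a slice. If the fibers also have dimension at most $7n/16$, the Hopf fibration itself is the only inhomogeneous example.
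\end{abstract}

\maketitle

\section{Introduction}

A map between metric spaces is a \emph{submetry} if it takes each ball onto the ball of equal radius around the image of its center. A submetry defined on a Riemannian manifold is \emph{transnormal} if all its fibers are manifolds. The regularity theory of \cite{KL}, \cite{L}, \cite{LW2} studies a submetry through its differentials, which are governed by submetries of round spheres. It leaves open what these spherical models are. The basic question is when they are \emph{homogeneous}, that is, when their fibers are the orbits of a compact group of orthogonal maps.

The answer is known in several situations. A regular Riemannian foliation of a round sphere is homogeneous or the octonionic Hopf fibration $\Sp^{15}\to\Sp^8$, by work of Gromoll--Grove, Wilking and Lytchak--Wilking \cite{GG}, \cite{Wil}, \cite{LW1}. Radeschi proved homogeneity for singular Riemannian foliations with leaves of dimension at most $3$ \cite{R1}. Thorbergsson proved it for irreducible polar foliations of codimension at least $2$ \cite{Th}. On the other hand, Clifford systems give inhomogeneous examples in every codimension \cite{FKM}, \cite{R2}.

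We prove a homogeneity theorem which allows singular fibers, needs no polarity, and bounds the dimension of the fibers only linearly in the dimension of the sphere.

Let $P:\Sp^{n-1}\to Y$ be a transnormal submetry with connected fibers, and let $l=n-1-\dim Y$ be the maximal dimension of a fiber. We extend the decomposition into fibers conically to $\R^n$. A linear subspace is \emph{saturated} if it is a union of fibers. It is \emph{isolated} if it is saturated and no other nearby subspace of the same dimension is saturated. We call $P$ \emph{isotypic} if $0$ and $\R^n$ are the only isolated subspaces. For a representation this means that it is a multiple of an irreducible one. Submetries without proper saturated subspaces, Hopf fibrations and Clifford foliations are isotypic.

Each point of $\R^n$ has a \emph{slice}, the induced decomposition of the normal space to its stratum, see Section \ref{sec:prel}. We call the point \emph{octonionic} if the slice is the cone over the octonionic Hopf fibration.

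\begin{thm}\label{thm:main}
Let $P:\Sp^{n-1}\to Y$ be an isotypic transnormal submetry with connected fibers. If $l<\dim Y$, then one of the following holds.
\begin{enumerate}
\item $P$ is homogeneous.
\item $P$ is the octonionic Hopf fibration.
\item $l>\frac7{16}n$ and some point of the sphere is octonionic.
\end{enumerate}
\end{thm}

The Hopf fibration has $l=\frac7{16}n$. Thus it has the smallest possible fibers, in the following sense.

\begin{cor}\label{cor:main}
Let $P$ be as in Theorem \ref{thm:main}, with $l<\dim Y$ and $l\le\frac7{16}n$. Then $P$ is homogeneous or the octonionic Hopf fibration.
\end{cor}

The hypothesis $l<\dim Y$ cannot be relaxed to $l\le\dim Y+1$. The Clifford foliation of $\Sp^{15}$ with $7$-dimensional base has $l=8$, is inhomogeneous and has no octonionic point \cite{R2}. We do not settle the case $l=\dim Y$, and we do not know whether alternative (3) ever occurs.

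It is an open question whether a transnormal submetry with smooth connected fibers must be a singular Riemannian foliation \cite{MR1}, \cite{LW2}. We do not assume this, so Corollary \ref{cor:main} answers the question affirmatively in its range.

If $P$ is not assumed to be isotypic, inhomogeneity still forces large fibers transversally to some subspace:

\begin{thm}\label{thm:general}
Let $P:\Sp^{n-1}\to Y$ be an inhomogeneous transnormal submetry with connected fibers. Then there is an isolated subspace $V_0\subset\R^n$, possibly $0$, whose fibers have maximal dimension $l-j$ with $j>0$, such that
$$\operatorname{codim}V_0\le\max\{2j+1,\ \tfrac{16}7j\}\,.$$
\end{thm}

Both theorems rest on a criterion in terms of strata. For $p\in\R^n$, let $w(p)$ be the codimension of the stratum of $p$, and let $l-j(p)$ be the dimension of the fiber through $p$.

\begin{thm}\label{thm:crit}
Let $P:\Sp^{n-1}\to Y$ be a transnormal submetry with connected fibers. Assume that every $p\in\R^n$ with $j(p)>0$ satisfies $w(p)\ge2j(p)+2$ and is not octonionic. Then $P$ is homogeneous.
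\end{thm}

To prove Theorem \ref{thm:crit}, we complexify and show that the sheaf of vertical vector fields is a trivial vector bundle along a suitable projective plane. Its sections then extend to Killing fields, by the argument familiar from Horrocks' splitting criterion \cite{OSS}. The classification of regular foliations \cite{LW1} starts the induction; we do not reprove it.

The second ingredient, Proposition \ref{prop:linear}, says that a stratum which violates the inequality of Theorem \ref{thm:crit} in an extremal way is linear. Its proof uses the Jordan algebra of quadratic basic polynomials introduced by Mendes and Radeschi \cite{MR2}.

\section{Preliminaries: Systems and their slices}\label{sec:prel}

\subsection{Systems}
Let $V$ be a Euclidean space of dimension $n$. A \emph{system} $\F$ on $V$ is the decomposition of $V$ into the origin and the positive multiples of the fibers of a transnormal submetry of the unit sphere with connected fibers. Its members, the \emph{leaves}, are compact, connected and pairwise equidistant. We write $L_x$ for the leaf through $x$, and $T_x$ and $H_x$ for its tangent and normal space at $x$. We use the following known facts.

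\smallskip
(F1) The leaves are smooth \cite[Theorem 1.5]{LW2}. They are the level sets of a polynomial map $\rho:V\to\R^N$ with homogeneous components \cite[Theorem A]{MR1}; see \cite{LR} for foliations. In particular, they are real analytic.

(F2) A line normal to one leaf is normal to every leaf it meets. Let $x,x'$ lie on one leaf and let $\xi\in H_x$, $\xi'\in H_{x'}$ be short. If $x+s\xi$ and $x'+s\xi'$ lie on a common leaf for $s=1$, then they do so for all $s\in\R$ \cite[Section 12]{KL}, \cite[Section 3]{MR1}.

(F3) The foot point projection onto $L_p$ restricts to a submersion on each nearby leaf $L'$ \cite[Proposition 1.3]{L}, \cite[Appendix B]{MR1}. The components of the sets $(L'-p)\cap H_p$ and their multiples form a system $\F_p$ on $H_p$ \cite[Section 3.2, Theorem D]{MR1}.
\smallskip

By (F3), $\dim L_x$ is lower semicontinuous. Its maximum is denoted by $l$. Points with $\dim L_x=l$ are \emph{regular}, all others are \emph{singular}. By (F1), regular points are dense and $d\rho$ has generic rank $n-l$.

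By (F2), every dilation, including $-\mathrm{Id}$, maps leaves to leaves. Since $x\in H_x$ for all $x$, applying (F2) to the line through $x$ and $\xi$ gives
\begin{equation}\label{eq:sym}
\xi\in H_x\iff x\in H_\xi\,.
\end{equation}

A smooth function on an open set is \emph{basic} if it is locally constant along the leaves. A vector $v$ is \emph{fixed} if $\{v\}$ is a leaf or, equivalently, if $\la v,\cdot\ra$ is basic. The fixed vectors form a subspace. The system is the product of the decomposition of this subspace into points and a system on its orthogonal complement.

\subsection{Slices and strata}
Write $H_p=H'_p\oplus W_p$, where $H'_p$ is the space of fixed vectors of $\F_p$. The system induced on $W_p$ is the \emph{slice} at $p$. We have $p\in H'_p$, and $\nabla f(p)\in H'_p$ for every basic $f$. Let $L^p_x$ denote the leaf of $\F_p$ through $x\in H_p$. Since $p$ is fixed, (F2) gives $L^p_x\subset L_x$.

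Let $U\subset L_p$ be a small ball around $p$. Consider the tube of all points $x+\xi$ with $x\in U$ and $\xi\in H_x$ short. The components of the intersections of leaves with this tube are called \emph{plaques}. By (F3), a plaque is a fiber bundle over $U$ whose fiber over $x$ is a leaf of $\F_x$. Hence the plaques define bijections
$$\iota_x:H_p/\F_p\to H_x/\F_x\,,$$
which commute with dilations and depend continuously on $x$.

\begin{lem}\label{lem:iota}
For $x$ close to $p$, the map $\iota_x$ is an isometry.
\end{lem}

\begin{proof}
Let $Q,Q'$ be plaques close to $U$. A shortest segment to $Q'$ from a point of $Q$ near $p$ is normal to $Q'$, hence to $Q$. By the first variation formula, the distance to $Q'$ is constant on $Q$ near $p$. Apply this to the plaques through $p+\varepsilon\xi$ and $p+\varepsilon\zeta$, and divide by $\varepsilon$. Evaluated over $x$, the result converges to the distance between $\iota_x[\xi]$ and $\iota_x[\zeta]$ as $\varepsilon\to0$.
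\end{proof}

Thus $\iota_x$ restricts to a linear isometry $H'_p\to H'_x$. Every $\varphi\in H'_p$ extends to the analytic normal field $\hat\varphi(x)=\iota_x\varphi$ on $U$. We have $\hat p(x)=x$. By (F2), $\hat\varphi$ maps $U$ into $L_\varphi$. We put
$$B_\varphi:=d\hat\varphi(p):T_p\to V,\qquad\lambda_\varphi(x+\xi):=\la\hat\varphi(x),\xi\ra\,.$$
By Lemma \ref{lem:iota}, $\lambda_\varphi$ is an analytic basic function on the tube. Its gradient along $U$ is $\hat\varphi$.

Near a regular point, these functions show that $\F$ is given by an analytic Riemannian submersion. By (F2) and continuity we obtain, on any open set:
\begin{equation}\label{eq:basic}
f,g\text{ basic}\ \Longrightarrow\ \la\nabla f,\nabla g\ra\text{ and }\rho\circ(\mathrm{id}+s\nabla f)\text{ are basic},\quad s\in\R.
\end{equation}

The \emph{strata} are the connected components of the level sets of $\dim L_x$. Near $p$, the stratum of $p$ consists of the points $x+\hat\varphi(x)$. It is therefore a submanifold with tangent space $T_p\oplus H'_p$ and normal space $W_p$. The \emph{type} of $p$ is the pair
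$$(w(p),j(p)):=(\dim W_p,\ l-\dim L_p)\,.$$
The number $j(p)$ is the maximal leaf dimension of the slice.

Nearby strata are unions of plaques, hence transverse to $p+H_p$. So for short $\xi\in H_p$, the type of $p+\xi$ in $\F$ is the type of $\xi$ in $\F_p$. In particular, every type occurring in a slice occurs in $V$.

We will use the following classification \cite[Corollary 1.2]{LW1}: \emph{a Riemannian foliation of a round sphere, of positive dimension and codimension, is either the octonionic Hopf fibration or given by an isometric action of $\R$ or $\Sp^3$ with discrete isotropy groups.} Consequently, $p$ is octonionic if and only if it has type $(16,7)$ and all nearby points outside its stratum are regular. So if a slice contains an octonionic point, then $V$ contains one.

The first part of the next lemma is a variant of \cite[Corollary 1.4]{L}.

\begin{lem}\label{lem:line}
Let $x\in H_q$. Then $\dim L_x\le\dim L_q+\dim L^q_x$. If $q\in H'_x$, then equality holds, $x$ has the same type in $\F$ and in $\F_q$, and the map $B_q:T_x\to V$ satisfies $\ker B_q\subset T_xL^q_x$.
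\end{lem}

\begin{proof}
Put $y_s=q+s(x-q)$. For small $s\ne0$ of either sign, the type of $y_s$ in $\F$ is the type of $x$ in $\F_q$. The same argument applies at every point of the line. Hence the type of $y_s$ is constant outside a discrete set. The inequality follows by semicontinuity. If $q\in H'_x$, then $y_s$ lies in the stratum of $x$ for $s$ near $1$. This gives the equality of types and dimensions.

Let $B_qt=0$. The map $x'\mapsto(1-s)\hat q(x')+sx'$ takes values in $L_{y_s}$, so $t\in T_{y_s}$ for $s\neq0$. By \eqref{eq:sym}, $x'$ is normal to $L_q$ at $\hat q(x')$. Differentiating in the direction $t$ gives $t\in H_q$. For small $s\neq0$ we conclude $t\in T_{y_s}\cap H_q=T_{y_s}L^q_{y_s}=T_xL^q_x$.
\end{proof}

\section{Strata of minimal defect}

For $c\ge2$ define the \emph{defect} $\delta_c(p):=w(p)-c\cdot j(p)$. It is constant on strata and vanishes at regular points. We call a pair $(c,m)$ \emph{admissible} if $m\le0$ or $(c,m)=(2,1)$. The aim of this section is:

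\begin{prop}\label{prop:linear}
Let $m$ be the minimum of $\delta_c$ over all singular points, and assume that $(c,m)$ is admissible. Among the singular strata with $\delta_c=m$, those of maximal codimension are totally geodesic. If $c>2$, all of them are totally geodesic.
\end{prop}

\subsection{Quadratic basic polynomials}
For a system on a space $W$, let $J$ be the space of symmetric endomorphisms whose quadratic form is basic. It contains $\mathrm{Id}$. By \eqref{eq:basic} it is closed under $MN+NM$, so it is a Jordan algebra, as in \cite{MR2}. In particular, $J$ contains the spectral projections of its elements, and $eJe\subset J$ for each projection $e\in J$. We write $eJ=\{eM:M\in J\}$.

\begin{lem}\label{lem:jordan}
Consider a system on $W\ne0$ without nonzero fixed vectors. Assume that $m=\delta_c(0)\le\delta_c(u)$ for all singular $u$, and that $(c,m)$ is admissible. Then every projection $0\ne e\in J$ satisfies
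$$1+\dim eJ\le(c-1)\dim eW-(c-2)\,.$$
\end{lem}

\begin{proof}
Writing $e$ as a sum of minimal projections and adding the inequalities, we may assume that $e$ is minimal. Then $eJe=\R e$. Put $d=\dim eW$ and choose $0\ne u\in eW$. The subspace $eW$ is the zero set of a basic form, so it contains $L_u$. Therefore $\dim L_u\le d-1$, and $d\geq2$ because $u$ is not fixed.

For $M\in J$, the vector $Mu$ is the gradient of a basic function, so $Mu\in H'_u$. If $Mu=0$, then $eM^2e\in\R e$ vanishes, hence $eM=0$. Thus $\dim eJ\le\dim H'_u$. By definition,
$$\delta_c(u)=m-\dim H'_u+(c-1)\dim L_u\,.$$
If $\delta_c(u)\ge m$, we obtain $\dim eJ\le(c-1)(d-1)$, which is the claim.

Otherwise $u$ is regular and $(c,m)=(2,1)$. Then $\dim H'_u=\dim L_u+1\le d$, so $\dim W\le2d-1$. For $M\in J$ we have $eM(1-e)Me\in\R e$. Hence $(1-e)M$ is zero or injective on $eW$, and the second case is excluded by dimension. So $\dim eJ=1\le d-1$.
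\end{proof}

\subsection{Second fundamental forms}
Fix a point $p\ne0$ with stratum $\Sigma$, and abbreviate $T=T_p$, $H'=H'_p$, $W=W_p$. From now on $J$ is the Jordan algebra of the slice $W$.

For $\xi\in H_p$, let $S_\xi:T\to T$ be the symmetric map sending $t$ to the tangential part of the derivative of a normal extension of $\xi$. Thus $S_p=\mathrm{Id}$. For $\varphi\in H'$ define $\alpha_\varphi:H_p\to T$ by
$$B_\varphi t=S_\varphi t+\alpha_\varphi^*t\,,$$
and put $a_\varphi:=\alpha_\varphi|_W$. Then $\alpha_p=0$, and $\alpha_\varphi\psi=-\alpha_\psi\varphi$ for $\varphi,\psi\in H'$. For $h\in W$, the second fundamental form $\II$ of $\Sigma$ satisfies
\begin{equation}\label{eq:II}
\la\II(t,t'),h\ra=-\la S_ht,t'\ra,\quad\la\II(t,\varphi),h\ra=\la a_\varphi h,t\ra,\quad\II(\varphi,\psi)=0.
\end{equation}
For $\eta\in H'$ put
$$K(\eta):=\{\varphi\in H':\alpha_\eta\varphi=0\}\,.$$
This space contains $p$ and $\eta$, and $\varphi\in K(\eta)$ if and only if $\eta\in K(\varphi)$.

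\begin{lem}\label{lem:ident}
Let $\varphi,\psi,\eta\in H'$.
\begin{enumerate}
\item For $k\ge0$, the polynomial $\xi\mapsto\la S_\xi^k\alpha_\varphi\xi,\alpha_\psi\xi\ra$ is basic for $\F_p$.
\item If $\varphi\in K(\eta)$, then $\la B_\eta t,B_\varphi t'\ra$ is symmetric in $t,t'\in T$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiate $\lambda_\varphi$ along $p+H_p$, and along curves $x+\xi(x)$ with $\xi(x)$ parallel in the normal bundle. This gives
$$\nabla\lambda_\varphi(p+\xi)=\varphi+(1+S_\xi)^{-1}\alpha_\varphi\xi\,.$$
The same formula holds over each $x\in U$. By \eqref{eq:basic}, the function
$$\la(1+S_\xi)^{-2}\alpha_\varphi\xi,\alpha_\psi\xi\ra$$
is constant on plaques. Its homogeneous parts in $\xi$ give (1).

Taking $\psi=\varphi$ and $\xi=\varepsilon\hat\eta(x)$, we see that $\alpha_\varphi\eta=0$ persists at all $x\in U$. So the $1$-form $\la d\hat\varphi,\hat\eta\ra$ vanishes on $U$. The vanishing of its exterior derivative is (2).
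\end{proof}

\begin{lem}\label{lem:focal}
Let $q\in H'\setminus\R p$. Assume that the stratum $\Sigma^q$ of $p$ in $\F_q$ is totally geodesic. Then $\II(v,v')=0$ for all $v,v'\in\ker B_q+K(q)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:line}, points $x\in\Sigma^q$ satisfy $\dim L_x\le\dim L_p$. By semicontinuity, $\Sigma^q\subset\Sigma$ near $p$. Hence $\II$ vanishes on $T_p\Sigma^q$. This space contains $\ker B_q$ by Lemma \ref{lem:line}.

Let $\varphi\in K(q)$ and let $x=p+\varepsilon\varphi$ with $\varepsilon$ small. Then $T_x=(1+\varepsilon B_\varphi)T$ is orthogonal to $q$. Since $\Sigma$ contains a neighborhood of $p$ in $H'$, we have $q\in H'_x$. Lemma \ref{lem:line} yields $\dim L^q_x=\dim L^q_p$. Thus $x\in\Sigma^q$ and $\varphi\in T_p\Sigma^q$.
\end{proof}

\subsection{The dimension count}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Suppose that a singular stratum of type $(w,j)$ with $w-cj=m$ is not totally geodesic. Among $V$ and its iterated slices, choose one of minimal dimension which contains a stratum $\Sigma$ of this type that is not totally geodesic. Call it $\tilde V$. It has no nonzero fixed vectors, and all its types occur in $V$. We work in $\tilde V$ and will show that, for $p\in\Sigma$,
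\begin{equation}\label{eq:goal}
\dim H'\le(c-1)\dim T-(c-2)\,.
\end{equation}
Granting this, the origin of $\tilde V$ has type $(w+\dim T+\dim H',\,j+\dim T)$ and defect at most $m-(c-2)$. This type occurs in $V$. For $c>2$ this contradicts the definition of $m$. For $c=2$ it shows that $w$ was not maximal. So \eqref{eq:goal} proves the proposition.

For $q\in H'\setminus\R p$, the slice at $q$ has smaller dimension than $\tilde V$, and $\Sigma^q$ has type $(w,j)$ by Lemma \ref{lem:line}. By minimality, Lemma \ref{lem:focal} applies to every such $q$. Also, Lemma \ref{lem:jordan} applies to $W$.

\smallskip
\emph{Case 1: the maps $a_\varphi$ vanish at all points of $\Sigma$.} Choose $p$ with $\II\ne0$. By \eqref{eq:II}, $S_h\ne0$ for some $h\in W$; in particular $T\neq0$. It suffices to show $H'=\R p$.

Suppose $\eta\in H'\setminus\R p$. Along $\Sigma$, the field $Z=\nabla\lambda_\eta$ lies in the kernel of $\II$. By the Codazzi equation, $\II(\nabla_vZ,v')$ is symmetric in $v,v'\in T_p\Sigma$. For $v,v'\in T$ this says that $S_h$ commutes with $S_\eta$.

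For $v=\varphi\in H'$, the symmetry of the Hessian of $\lambda_\eta$ shows that the $T$-component of $\nabla_\varphi Z$ is $\alpha_\eta\varphi$. Taking $v'\in T$, we get $S_h\alpha_\eta\varphi=0$.

Choose a common eigenvector $t$ with $S_ht\ne0$ and $S_\eta t=\mu t$. Then $t$ is orthogonal to $\alpha_\eta H'$, so $B_\eta t=\mu t$. Thus $B_qt=0$ for $q=\eta-\mu p$. Lemma \ref{lem:focal} gives $\II(t,t)=0$, contradicting $\la S_ht,t\ra\ne0$.

\smallskip
\emph{Case 2: at some $p\in\Sigma$, not all $a_\varphi$ vanish.} We first analyze an arbitrary $\eta\in H'\setminus\R p$. Let $C\subset T$ be the orthogonal complement of $\sum_{k\ge0}S_\eta^k\alpha_\eta H'$. It is invariant under $S_\eta$.

Let $\varphi\in K(\eta)$. Substitute $\xi=\eta+h$ with $h\in W$ in Lemma \ref{lem:ident}(1). The homogeneous parts in $h$ are basic on $W$. The linear part is $\la S_\eta^ka_\varphi h,\alpha_\psi\eta\ra$, and it vanishes because $W$ has no nonzero fixed vectors. Hence
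$$a_\varphi W\subset C\,.$$
If also $\psi\in K(\eta)$, the quadratic part is $\la S_\eta^ka_\varphi h,a_\psi h\ra$.

Let $C_\mu\subset C$ be an eigenspace of $S_\eta$, and let $b_\varphi:W\to C_\mu$ be the corresponding component of $a_\varphi$. The projection of $C$ onto $C_\mu$ is a polynomial in $S_\eta$. Therefore
\begin{equation}\label{eq:b1}
b_\varphi^*b_\psi+b_\psi^*b_\varphi\in J\qquad\text{for }\varphi,\psi\in K(\eta).
\end{equation}
For $t\in C_\mu$ we have $B_\eta t=\mu t+b_\eta^*t$. So Lemma \ref{lem:ident}(2) shows that
\begin{equation}\label{eq:b2}
b_\eta b_\varphi^*\ \text{ is symmetric.}
\end{equation}
If $b_\eta^*t=0$, then $B_qt=0$ for $q=\eta-\mu p$. Since $K(q)=K(\eta)$, Lemma \ref{lem:focal} and \eqref{eq:II} give $b_\varphi^*t=0$. Thus
\begin{equation}\label{eq:b3}
b_\varphi W\subset b_\eta W\,.
\end{equation}

Put $N=b_\eta^*b_\eta\in J$, and let $e=e_\mu\in J$ be the projection onto the image of $N$. By \eqref{eq:b3}, $b_\varphi=b_\eta X$ for a unique endomorphism $X=eX$ of $W$. We claim that $X\in eJ$.

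By \eqref{eq:b2}, $eXe$ is symmetric. So $M:=X+X^*-eXe$ satisfies $eM=X$. It lies in the space $\mathcal S$ of symmetric maps with $(1-e)M(1-e)=0$. By \eqref{eq:b1},
$$NM+MN=NX+X^*N\in J\cap\mathcal S\,.$$
The operator $M\mapsto NM+MN$ is injective on $\mathcal S$ and preserves $J\cap\mathcal S$, so it maps $J\cap\mathcal S$ onto itself. Hence $M\in J$, proving the claim. We conclude that
\begin{equation}\label{eq:count}
\dim\{a_\varphi:\varphi\in K(\eta)\}\le\sum_\mu\dim e_\mu J,\qquad\sum_\mu\dim e_\mu W\le\dim C.
\end{equation}
In particular, if $a_\eta=0$ then $a_\varphi=0$ for all $\varphi\in K(\eta)$.

Now choose $\eta$ with $a_\eta\ne0$. Then some $e_\mu$ is nonzero. If $\varphi\in K(\eta)\setminus\R p$, then $\eta\in K(\varphi)$, and the last observation applied to $\varphi$ gives $a_\varphi\ne0$. So the kernel of $\varphi\mapsto a_\varphi$ on $K(\eta)$ is $\R p$. By \eqref{eq:count} and Lemma \ref{lem:jordan},
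$$\dim K(\eta)\le1+\sum_\mu\dim e_\mu J\le(c-1)\dim C-(c-2)\,.$$
Finally, $\alpha_\eta$ embeds $H'/K(\eta)$ into the orthogonal complement of $C$ in $T$. This gives \eqref{eq:goal}.
\end{proof}

\section{Vertical fields along a flat}

Let $G$ be the identity component of the stabilizer of $\rho$ in $O(V)$. Its Lie algebra $\g$ consists of all linear maps $K$ with $d\rho_x(Kx)=0$ for all $x$. Indeed, such maps are skew, since $|x|^2$ is constant on the level sets of $\rho$. The following statement contains Theorem \ref{thm:crit}.

\begin{thm}\label{thm:hom}
Assume that every singular point of $\F$ has $\delta_2\ge2$ and is not octonionic. Then:
\begin{enumerate}
\item $\dim G=l$, and the leaves are the $G$-orbits.
\item The set of $z\in V_\C$ with $\dim\g_\C z<l$ has codimension at least $2$.
\end{enumerate}
\end{thm}

The hypothesis passes to slices, and we argue by induction on $n$. We may assume that $l>0$ and that there are no nonzero fixed vectors. Then $n\ge2l+2$, and the theorem holds for the slices at all $p\ne0$.

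\subsection{Flats}
A subspace $E\subset V$ is \emph{flat} if $E\subset H_x$ for all $x\in E$. By \eqref{eq:sym}, it suffices that $E$ has a basis $x_i$ with $x_i\in H_{x_k}$ for all $i,k$. A flat $2$-plane is \emph{good} if all its nonzero points are regular.

\begin{lem}\label{lem:good}
The pairs spanning a good plane are dense among all pairs $(x,\xi)$ with $x$ regular and $\xi\in H_x$. If $\sigma$ is a good plane and $0\ne x\in\sigma$, then the complex linear extension $B_\zeta:T_x\otimes\C\to V_\C$ is injective for all $0\ne\zeta\in\sigma_\C$.
\end{lem}

\begin{proof}
The pairs $(x,\xi)$ form a manifold of dimension $2n-l$. Suppose that the plane they span contains a unit vector $p$ in a singular stratum of type $(w,j)$. Then $x\in H_p$ and $\xi\in\R p+\R x$. Such pairs depend on at most
$$(n-w-1)+(n-l+j)+2=2n-l+1-(w-j)$$
parameters. Since $w-j\ge2$, they form a null set.

If $\zeta$ is real, $B_\zeta$ is injective by Lemma \ref{lem:line}. If $\zeta$ is not a multiple of a real vector, we may assume $\zeta=sx+\xi$ with $\xi$ real and $s\notin\R$. Then the tangential part $s+S_\xi$ of $B_\zeta$ is invertible.
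\end{proof}

\begin{lem}\label{lem:two}
If the leaves are the orbits of a connected $l$-dimensional subgroup $G'\subset G$, then $G'=G$ and Theorem \ref{thm:hom} holds for $\F$.
\end{lem}

\begin{proof}
Let $\sigma\ni x$ be as in Lemma \ref{lem:good}. For $K$ in the Lie algebra $\g'$ of $G'$ we have $K\xi=B_\xi(Kx)$ for $\xi\in H_x$. Also, $K\mapsto Kx$ is injective on $\g'$. Hence the algebraic cone $\{z:\dim\g'_\C z<l\}$ meets $\sigma_\C$ only in $0$, so it has codimension at least $2$.

Any $K\in\g$ is a linear combination of a basis of $\g'$ with rational coefficients of degree $0$. These are holomorphic outside that cone, hence constant.
\end{proof}

If $0$ is the only singular point, then $\F$ restricts to a Riemannian foliation of the unit sphere which is not the octonionic Hopf fibration. By the classification quoted in Section \ref{sec:prel} and Lemma \ref{lem:two}, we are done.

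So assume that some $p\ne0$ is singular. Choose a regular $x\in H_p$. Then
$$\dim(H_p\cap H_x)\ge n-2l+j(p)\ge3\,,$$
and this intersection contains $p$ and $x$. Therefore:
\begin{equation}\label{eq:flat}
\text{There is a $3$-dimensional flat $E$ containing a regular point.}
\end{equation}

\subsection{Local triviality}
Since $\F$ is not assumed to be a singular foliation, we first have to trivialize it along each leaf.

\begin{lem}\label{lem:triv}
Let $p\ne0$. There are linear isometries $\Theta_x:H_p\to H_x$, analytic in $x\in L_p$ near $p$, such that $\Theta_p=\mathrm{Id}$ and
$$\rho(x+\Theta_x\xi)=\rho(p+\xi)\qquad\text{for all }\xi\in H_p\,.$$
\end{lem}

\begin{proof}
Identify the spaces $H_x$ with $H=H_p$ by an analytic orthonormal frame, and put $\rho_x(\xi)=\rho(x+\xi)$. By induction, $\F_x$ is given by the orbits of a compact connected group $G_x\subset O(H)$ of dimension $j(p)$. This group is the identity component of the stabilizer $\hat G_x$ of $\rho_x$.

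As $x\to p$, the group $G_x$ lies in arbitrarily small neighborhoods of $\hat G_p$. By the theorem of Montgomery--Zippin \cite[II.5.6]{Br}, there are $k_x\in O(H)$ with $k_x\to1$ and $k_x^{-1}G_xk_x\subset\hat G_p$. Comparing dimensions, $k_x^{-1}G_xk_x=G_p$.

By Lemma \ref{lem:iota}, $k_x^{-1}\iota_x$ is an isometry of $H/G_p$. It fixes the origin and tends to the identity. A theorem of Mendes \cite[Theorem A]{Men} states that, for an orthogonal representation of a compact group, each element of the identity component of the isometry group of the orbit space lifts to an equivariant isometry. So for $x$ near $p$, the map $\iota_x$ is induced by some $g_x\in O(H)$. Then $\rho_x\circ g_x=\rho_p$.

Thus $x\mapsto\rho_x$ is an analytic map into a single $O(H)$-orbit in a finite-dimensional space of polynomial maps. The orbit is an analytic submanifold and the orbit map has analytic local sections. Hence $g_x$ can be chosen analytically, with $g_p=1$.
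\end{proof}

\subsection{The vertical sheaf}
Let $\T$ be the sheaf of holomorphic vector fields on $V_\C$ which annihilate $\rho$. It is a saturated coherent subsheaf of rank $l$ of the tangent sheaf, and it is invariant under dilations. Its sections which are homogeneous of degree $1$ define a subsheaf of $V_\C\otimes\mathcal O(1)$ on $\PP(V_\C)$, also denoted by $\T$.

\begin{lem}\label{lem:free}
The sheaf $\T$ is locally free at every nonzero point of the complexification of a flat. At the nonzero points of the complexification of a good plane it is a subbundle of the tangent bundle.
\end{lem}

\begin{proof}
Consider first a real point $p\ne0$. By Lemma \ref{lem:triv}, there are analytic coordinates $(x,\xi)$ near $p$ in which $\rho$ does not depend on $x$. The coordinate fields in the $x$-directions, together with a basis of the Lie algebra of $G_p$, give $l$ sections of $\T$. By the inductive hypothesis (2), they are pointwise independent outside a set of complex codimension at least $2$. By Hartogs' theorem they generate $\T$ freely near $p$. If $p$ is regular, they span a subbundle.

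Now let $z$ lie in the complexification of a flat and not be a multiple of a real vector. Its real and imaginary parts span a flat plane. After multiplying $z$ by a complex number, we may write $z=p+i\xi$, where the leaf of $p$ has maximal dimension among the points of this plane. Then $\xi\in H'_p$.

Put $\Phi_s=\mathrm{id}+s\nabla\lambda_\xi$, extended holomorphically to a neighborhood of $p$. By \eqref{eq:basic}, the germs of $\T$ at $p$ annihilate $\rho\circ\Phi_s$ for all real $s$. The expression is polynomial in $s$, so this also holds for $s=i$.

We have $\Phi_i(p)=z$. The differential $1+i\operatorname{Hess}\lambda_\xi(p)$ is invertible, since the Hessian is real and symmetric. Thus $\Phi_i$ is a local biholomorphism taking $\T$ near $p$ into $\T$ near $z$. Both sheaves are saturated of the same rank, so they correspond under $\Phi_i$. This reduces both claims to real points.
\end{proof}

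\begin{proof}[Proof of Theorem \ref{thm:hom}]
Let $E$ be as in \eqref{eq:flat}. By Lemma \ref{lem:free}, $\T$ is a vector bundle on a neighborhood $\Omega$ of $\PP(E_\C)$. By Lemma \ref{lem:good}, we can perturb $E$ to a $3$-dimensional space $E'$ such that
$$x\in\sigma\subset E'\subset H_x,\qquad Z:=\PP(E'_\C)\subset\Omega\,,$$
where $x$ is regular and $\sigma$ is a good plane. The space $E'$ need not be flat.

\smallskip
\emph{The bundle $\T|_Z$ is trivial.} Let $D\subset Z$ be the analytic set where $\T\to V_\C\otimes\mathcal O(1)$ fails to be injective on the fibers. By Lemma \ref{lem:free}, $D$ misses the line $\PP(\sigma_\C)$. So $D$ is finite.

For $t\in T_x$, the linear map $\zeta\mapsto B_\zeta t$ is a section of $V_\C\otimes\mathcal O(1)$ over $Z$. For real $\zeta$ near $x$, its value is tangent to $L_\zeta$ and thus lies in $\T$. By analytic continuation it is a section of $\T$ over $Z\setminus D$. By Hartogs' theorem it extends to a section of $\T|_Z$.

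A basis of $T_x$ gives $l$ such sections. By Lemma \ref{lem:good}, their determinant has no zero on the line $\PP(\sigma_\C)$. Since any two curves in $Z\cong\PP^2$ meet, it has no zero at all.

\smallskip
\emph{The sections extend to linear fields.} Let $\mathcal I$ be the ideal sheaf of $Z$, and let $Z_k$ be the infinitesimal neighborhood defined by $\mathcal I^{k+1}$. The sheaf $\T\otimes\mathcal I^k/\mathcal I^{k+1}$ is a sum of copies of $\mathcal O_Z(-k)$. For $k\ge1$ its $H^0$ and $H^1$ vanish. Therefore every section of $\T|_Z$ extends uniquely to all $Z_k$.

For $k\ge1$, every section of $\mathcal O(1)$ on $Z_k$ is the restriction of a unique linear form on $V_\C$. So the extensions of a given section are induced by a single linear map $K:V_\C\to V_\C$. The polynomial $d\rho_z(Kz)$ vanishes to infinite order along $E'_\C$, hence identically. Thus $K\in\g_\C$.

Conversely, each $K\in\g_\C$ is a section of $\T$. By the uniqueness of extensions it is determined by its restriction to $\T|_Z$. Hence $\dim\g=l$ and $\g x=T_x$.

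\smallskip
On a dense set of points, the $G$-orbits are therefore compact $l$-dimensional submanifolds of connected $l$-dimensional leaves. There the orbits coincide with the leaves. Both decompositions are equidistant, so they coincide everywhere. Lemma \ref{lem:two} completes the proof.
\end{proof}

\section{Conclusion}

\subsection{Linear strata}

\begin{lem}\label{lem:isol}
A totally geodesic stratum $\Sigma$ is open in an isolated subspace $V_0$. The leaves in $\Sigma$ have maximal dimension among the leaves in $V_0$.
\end{lem}

\begin{proof}
The stratum is invariant under positive dilations, so it is open in its span $V_0$.

For a leaf $L$, equidistance shows that $x\mapsto\max_{y\in L}\la x,y\ra$ is constant on leaves. The same holds for the leaf $-L$. Hence the orthogonal complement of any union of leaves is saturated. Applying this twice, we see that $V_0$ is saturated. The regular points of the induced system on $V_0$ are dense, which gives the second claim.

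Let $J$ be the Jordan algebra of $\F$. For $M\in J$ and $u\in\Sigma$ we have $Mu\in H'_u\subset V_0$. So $J$ preserves $V_0$. The squared distance to a saturated subspace $V_1$ is basic, so the orthogonal projection onto $V_1$ lies in $J$. It therefore commutes with the projection onto $V_0$. Commuting projections which are close to each other coincide.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Theorem \ref{thm:crit}, some singular point has $\delta_2\le1$ or is octonionic. In the second case its defect for $c=\frac{16}7$ is $0$.

Apply Proposition \ref{prop:linear} with $c=2$ in the first case and with $c=\frac{16}7$ in the second. We obtain a totally geodesic singular stratum of type $(w,j)$ with $w\le2j+1$ or $w\le\frac{16}7j$. By Lemma \ref{lem:isol}, its span is the required subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
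We may assume $l>0$. By Lemma \ref{lem:isol}, the only totally geodesic singular stratum is $\{0\}$. It has type $(n,l)$, and the assumption $l<\dim Y$ means $\delta_2(0)\ge2$. By Proposition \ref{prop:linear}, every singular point then has $\delta_2\ge2$.

If no point is octonionic, $P$ is homogeneous by Theorem \ref{thm:crit}. If the origin is octonionic, $P$ is the octonionic Hopf fibration.

Otherwise some $p\ne0$ is octonionic. Put $c=\frac{16}7$, so that $\delta_c(p)=0$. By Proposition \ref{prop:linear}, the minimum of $\delta_c$ over the singular points is attained only at the origin. Hence
$$n-\tfrac{16}7l=\delta_c(0)<\delta_c(p)=0\,.$$
This is alternative (3), which is excluded under the assumption of the corollary.
\end{proof}

\end{document}
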